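\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\begin{center}
\Large\textbf{A VARIATIONAL APPROACH TO DYNAMIC CONTACT\\ WITH COULOMB FRICTION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

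\begin{center}
\Large\textbf{Abstract}
\end{center}

We study the motion of a three-dimensional Kelvin--Voigt body which may hit an obstacle and slide along it. Non-penetration is imposed on the displacement, and friction obeys the pointwise Coulomb law. Neither law is regularized. We prove that global weak solutions exist for all data of finite energy, provided that the friction coefficient lies below a threshold independent of the data and of the elastic energy. No threshold is needed if the viscosity does not couple normal and tangential motion, as for two mirror-symmetric bodies in planar contact. The elastic energy may be non-convex, the friction coefficient may depend on the slip and its rate, and the solutions satisfy the energy balance. They are obtained by a minimizing movements scheme in which the contact pressure enters the dissipation potential as a state variable, frozen at the previous time step.

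\section{Introduction}

This article concerns solids which collide with other bodies and rub against them, as happens in brakes, tires and geological faults. The standard description of such a contact consists of two laws. The \textit{Signorini condition} says that the gap $\gamma$ and the contact pressure $\sigma$ are non-negative and that one of them vanishes. \textit{Coulomb's law} bounds the friction force $-\tau$ by a multiple of the pressure and lets it oppose the slip velocity $v_{\rm slip}$ as strongly as this bound allows:
\begin{equation}\label{laws}
\gamma\ge0,\quad \sigma\ge0,\quad \gamma\sigma=0,\qquad\qquad |\tau|\le\mu\sigma,\quad \tau\cdot v_{\rm slip}=\mu\sigma|v_{\rm slip}| .
\end{equation}
The second law contains a product of two quantities which the energy estimate controls only in weak topologies. The existence theory has therefore been a difficult matter since the book of Duvaut and Lions \cite{DL}.

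In the static case, the first existence theorem is due to Ne\v{c}as, Jaru\v{s}ek and Haslinger \cite{NJH}. It requires a small friction coefficient and obtains compactness from additional tangential regularity of the solution. This method was developed further in \cite{EJK} and carried over to quasistatic elasticity in \cite{Andersson}. For the static problem in two dimensions, Ballard and Iurlano \cite{BI} removed the smallness condition for isotropic materials and showed that it cannot be dropped for anisotropic ones.

With inertia, the theory of bodies with frictional contact deals mainly with viscoelastic materials. The frictionless problem is treated in \cite{AS,PS} and, for second-grade materials at large strains, in \cite{CGK}. The available results with friction modify at least one of the laws \eqref{laws}. The friction bound is prescribed in \cite{Jarusek}, and the pressure in Coulomb's law is replaced by an average in \cite{Cocou,KS}. Interpenetration is admitted in \cite{MO,JS}. The result closest to ours is that of Jaru\v{s}ek and Eck \cite{JE}, see also \cite{EJK}. They keep the pointwise Coulomb law, with a small coefficient, but impose the unilateral condition on the \textit{velocity}, so that a point which has left the obstacle can never return to it. To our knowledge, existence for the dynamic Kelvin--Voigt problem with both laws \eqref{laws} has remained open, even for linear materials and arbitrarily small $\mu>0$.

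In the present work we solve this problem for friction coefficients below a threshold, and for all friction coefficients if the viscosity has a decoupling property. The construction uses minimizing movements, as do Bene\v{s}ov\'a, Ne\v{c}asov\'a, Scherz and Schl\"omerkemper \cite{BNSS} in magnetoelasticity. They derive a seemingly non-variational law, the transport equation for the magnetization, from the same dissipation potential as the equation of motion. They then freeze the dependence of this potential on the state at the previous time step. In this way one step of De Giorgi's minimizing movements scheme \cite{DG} produces both laws, and no fixed point argument is required.

Our treatment of Coulomb's law is analogous, with the contact pressure in the role of the state. Each step is then a single minimization over the displacements which respect the obstacle. Unlike the state in \cite{BNSS}, however, the pressure enjoys no a priori compactness, and this is where the new arguments are needed. We do not prove additional regularity. Instead we show that any lack of compactness of the pressure is bounded by a multiple, smaller than one, of itself.

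The model and the notation are introduced in Section \ref{sec:model}. Section \ref{sec:approach} presents the scheme and the ideas of the proof. Weak solutions are defined in Section \ref{sec:main}, where the main result is stated, and Section \ref{sec:proof} contains its proof. Three auxiliary lemmas are proved in the appendix.

\section{Model and notation}\label{sec:model}

\subsection{Model}

The body occupies a bounded domain $\Omega\subset\R^3$ of class $C^{1,1}$. Contact may occur on a non-empty relatively open set $\Gamma_C\subset\partial\Omega$, whose closure we call $\Gamma$. The body is clamped on a closed, possibly empty set $\Gamma_D\subset\partial\Omega\setminus\Gamma$. The displacement $u$ and the velocity $v=\partial_tu$ take values in $\R^m$. Here $m=3$ for one body, while $m=6$ serves for two bodies (Remark \ref{rem:two}). They satisfy
\begin{align}
\rho\,\partial_tv-\operatorname{div}\big(P(\nabla u)+\B\nabla v\big)&=f &&\text{in }(0,\infty)\times\Omega,\label{pde}\\
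\big(P(\nabla u)+\B\nabla v\big)n&=-\sigma\big(\nu+\mu(x,u,v)\,\xi\big)&&\text{on }(0,\infty)\times\Gamma_C,\label{traction}\\
u\cdot\nu\le g,\qquad\sigma\ge0,\qquad\sigma\,(g-u\cdot\nu)&=0&&\text{on }(0,\infty)\times\Gamma_C,\label{signorini}\\
\xi=A\xi,\qquad|\xi|\le1,\qquad\xi\cdot Av&=|Av|&&\text{on }(0,\infty)\times\Gamma_C,\label{coulomb}
\end{align}
together with $u=0$ on $\Gamma_D$ and $u(0)=u_0$, $v(0)=v_0$. The tractions on the rest of the boundary are prescribed and will be included in $f$. In these equations $n$ is the outer normal, $\nu$ points into the obstacle, $g$ is the initial gap and $Av$ is the slip velocity. For one body, $A=I-\nu\otimes\nu$. We make the following assumptions.
\begin{itemize}
\item[(H1)] $g\in H^1(\Omega)$. The field $\nu:\overline\Omega\to\R^m$ is Lipschitz, with $|\nu|\le1$ in $\Omega$, $|\nu|=1$ on $\Gamma$ and $\nu=0$ near $\Gamma_D$. The map $A$ is a continuous field of orthogonal projections on $\Gamma$ with $A\nu=0$.
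\item[(H2)] The density $\rho$ and its reciprocal are positive and bounded. The viscosity $\B(x)$ is a symmetric linear map of $\R^{m\times3}$, Lipschitz in $x$, with $\B F:F\ge\beta|\operatorname{sym}F|^2$ for some $\beta>0$. For $m=6$, the symmetric part is taken in each $3\times3$ block.
\item[(H3)] $P=\partial_FW$ for a Carath\'eodory function $W(x,F)\ge0$ with $W(\cdot,0)\in L^1(\Omega)$, $P(\cdot,0)\in L^2(\Omega)$ and $|P(x,F)-P(x,F')|\le L|F-F'|$.
\item[(H4)] The friction coefficient $\mu:\Gamma\times\R^m\times\R^m\to[0,\bar\mu]$ is Lipschitz.
\end{itemize}
The classical problem corresponds to $m=3$, $\nu=n$ on $\Gamma$ and the energy of linear elasticity. No convexity of $W$ is assumed.

We call the viscosity \textit{decoupled} if there is a constant orthogonal projection $Q$ of $\R^m$ such that
\begin{equation}\label{decoupled}
Q\nu=\nu\ \text{ in }\Omega,\qquad AQ=0\ \text{ on }\Gamma,\qquad \B(x)(QF)=Q\,\B(x)F\ \text{ for all }x,F.
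\end{equation}

\begin{remark}[Finite displacements]\label{rem:finite}
If the obstacle is a half-space $\{z\cdot e\ge c\}$ with $|e|=1$, then \eqref{signorini} with $\nu=e$ on $\Gamma$ and $g=c-x\cdot e$ is the exact non-penetration condition for the deformation $x+u$. The viscous stress $\beta\nabla v$ of the multi-well models in \cite{FD} is decoupled, with $Q=e\otimes e$. This viscous stress is not frame-indifferent.
\end{remark}

\begin{remark}[Two bodies]\label{rem:two}
Let $\Omega\subset\{x_3>0\}$ and $\Gamma\subset\{x_3=0\}$. Let a second body occupy the mirror image $\mathsf R\Omega$, where $\mathsf R=\operatorname{diag}(1,1,-1)$. Suppose that the densities and viscosities of the two bodies are mirror images of each other, for instance constant, equal and isotropic. Their elastic energies may differ. If $u^+$ and $u^-$ are the two displacements, then $u=(u^+,\mathsf Ru^-\circ\mathsf R)$ solves \eqref{pde}--\eqref{coulomb} with $m=6$, $g=0$ and
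\[
\nu=-\tfrac1{\sqrt2}(e_3,e_3)\ \text{ on }\Gamma,\qquad A(a,b)=\tfrac12\big((a-b)',(b-a)'\big).
\]
Here the prime denotes the horizontal part, and the physical pressure is $\sigma/\sqrt2$. The tensor $\B$ acts in the same way on both blocks, so it is decoupled, with $Q(a,b)=\frac12(a+b,a+b)$.
\end{remark}

\subsection{Notation}\label{sec:notation}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\Omega)$, and $\|\cdot\|_*$ for the norm of $H^1(\Omega)^*$. As usual, $H^{-1}$ is the dual of $H^1_0(\Omega)$. Let $V$ be the closure in $H^1(\Omega;\R^m)$ of the smooth fields which vanish near $\Gamma_D$, and set
\[
\K:=\{u\in V:\ u\cdot\nu\le g\text{ a.e.\ on }\Gamma_C\},\qquad E(u):=\int_\Omega W(x,\nabla u)\,dx,\qquad b(w,\varphi):=(\B\nabla w,\nabla\varphi).
\]
By Korn's inequality, $a(w,\varphi):=b(w,\varphi)+(w,\varphi)$ is an equivalent scalar product on $V$. We define $G:V^*\to V$ by $a(G\ell,\varphi)=\la\ell,\varphi\ra$. A constant is called \textit{structural} if it depends only on $\Omega,\Gamma_C,\Gamma_D,\nu,\rho$ and $\B$. Constants with a numerical index, such as $c_1$ or $C_1$, are structural.

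Contact pressures belong to the weakly closed cone
\[
\M:=\{s\in H^1(\Omega)^*:\ \la s,\psi\ra\ge0\text{ whenever }\psi\ge0\text{ a.e.\ on }\Gamma_C\}.
\]
By the Riesz representation theorem, each $s\in\M$ is a non-negative measure on $\Gamma$. For Lipschitz functions $\psi$ we have $\int|\psi|\,ds=\la s,|\psi|\ra\le\|s\|_*\|\psi\|_{H^1}$. Hence the restriction to $\Gamma$ extends to a bounded linear map $H^1(\Omega)\to L^1(s)$, which commutes with Lipschitz compositions. In particular, every measure $\lambda$ with $|\lambda|\le s$ acts continuously on $H^1(\Omega)$.

The corresponding space of time-dependent functions is $\X:=L^2(\R;H^1(\Omega))\cap H^{1/2}(\R;L^2(\Omega))$, with
\[
\|y\|_\X^2:=\int_\R\|y\|_{H^1}^2\,dt+\int_\R\int_\R\frac{\|y(t)-y(s)\|^2}{|t-s|^2}\,ds\,dt .
\]
Smooth functions are dense in $\X$. We write $y\in\X_\loc$ if $\theta y\in\X$ for all $\theta\in C_c^\infty((0,\infty))$. A non-negative Radon measure $\sigma$ on $[0,\infty)\times\Gamma$ is said to have \textit{finite energy} if, for each compact $J\subset(0,\infty)$,
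\[
\int|y|\,d\sigma\le C_J\|y\|_\X\qquad\text{for all Lipschitz functions $y$ supported in }J\times\overline\Omega .
\]
As before, every $y\in\X_\loc$ then has a trace which is defined $\sigma$-a.e.\ and is locally $\sigma$-integrable on $(0,\infty)\times\Gamma$.

\section{Solution approach}\label{sec:approach}

Viscosity and friction can be derived from one dissipation potential,
\[
R(q;v):=\frac12\,b(v,v)+\int_\Gamma|Av|\,dq ,
\]
if the friction bound $q=\mu\sigma$ is regarded as part of the state. As in \cite{BNSS}, we evaluate the state at the previous time. Let $h>0$, $t_k=kh$ and $I_k=(t_{k-1},t_k]$, and let $f^k$ be the mean of $f$ over $I_k$. We start from $u^0=u_0$, $v^0=v_0$ and $\sigma^0=q^0=0$. For $k\ge1$, we let $u^k$ minimize
\begin{equation}\label{scheme}
F^k(u):=E(u)+h\,R\Big(q^{k-1};\frac{u-u^{k-1}}h\Big)+\frac12\int_\Omega\rho\,\Big|\frac{u-u^{k-1}}h-v^{k-1}\Big|^2dx-\la f^k,u\ra
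\end{equation}
over $\K$. The state is then updated by $v^k:=(u^k-u^{k-1})/h$ and
\begin{align}
\la\sigma^k,\psi\ra&:=\la f^k,\psi\nu\ra-\Big(\rho\frac{v^k-v^{k-1}}h,\psi\nu\Big)-b(v^k,\psi\nu)-\big(P(\nabla u^k),\nabla(\psi\nu)\big),\label{update}\\
q^k&:=\mu(x,u^k,v^k)\,\sigma^k.\nonumber
\end{align}
Problems with a given friction bound also underlie the fixed point method of \cite{NJH}. Here only one such problem is solved in each step.

The limit $h\to0$ rests on a simple observation. Suppose that $\varphi_h\rightharpoonup0$ in a space which embeds compactly into $L^2$ and in which taking the modulus does not increase the norm. Then $|\varphi_h|\rightharpoonup0$ as well. If $|\tau_h|\le\bar\mu\sigma_h$ and $\sigma_h\rightharpoonup\sigma$ in the dual space, it follows that
\[
|\la\tau_h,\varphi_h\ra|\le\bar\mu\,\la\sigma_h-\sigma,|\varphi_h|\ra+o(1).
\]
So the lack of compactness of the friction force is at most $\bar\mu$ times that of the pressure. Conversely, the sign in the Signorini condition should bound the latter by a multiple of the former.

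At the level of velocities, this sign is available only once we know that the limit pressure does no work. That requires the complementarity condition in the limit, which is itself in doubt: the approximate bodies could rest on microscopic asperities while the limit body has a positive gap. We therefore use the observation twice.

First we integrate the equation in time and work with the impulses of the contact forces, which are familiar from Moreau's treatment of rigid bodies \cite{Moreau}. The normal impulse increases with time. A pointwise potential estimate thus provides one majorant for the response of the body at all earlier times. This yields strong convergence of the displacements (Lemma \ref{lem:disp}) and then the Signorini condition (Lemma \ref{lem:sig}).

Second, we return to the velocities and argue in a discrete version of $\X$ (Lemma \ref{lem:vel}). The half derivative in time comes from the equation in the interior of the body by interpolation, an idea which appears in the contact literature in \cite{Jarusek,EJK}. The non-convex elastic stress is handled by a Gronwall argument in the spirit of \cite{FD}.

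\section{Weak solutions and main result}\label{sec:main}

\begin{definition}\label{def}
Assume (H1)--(H4), and let $u_0\in\K$, $v_0\in L^2(\Omega;\R^m)$ and $f\in L^2_\loc([0,\infty);V^*)$. A triple $(u,\sigma,\xi)$ is a weak solution of \eqref{pde}--\eqref{coulomb} if the following statements hold.
\begin{itemize}
\item[(i)] $u\in H^1_\loc([0,\infty);V)$, $u(0)=u_0$ and $u(t)\in\K$ for all $t$. The velocity $v=\partial_tu$ belongs to $\X_\loc$ and is weakly continuous in $L^2(\Omega)$, with $v(0)=v_0$.
\item[(ii)] $\sigma$ is a non-negative Radon measure of finite energy on $[0,\infty)\times\Gamma$ with $\sigma(\{t\}\times\Gamma)=0$ for all $t$. The field $\xi$ is Borel measurable, and $\sigma$-a.e.
\[
u\cdot\nu=g,\qquad \xi=A\xi,\qquad|\xi|\le1,\qquad\xi\cdot Av=|Av| .
\]
\item[(iii)] For all $\varphi\in C^1_c([0,\infty)\times\overline\Omega;\R^m)$ which vanish near $\Gamma_D$,
\begin{equation}\label{weak}
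\int_0^\infty\!\Big[-(\rho v,\partial_t\varphi)+b(v,\varphi)+(P(\nabla u),\nabla\varphi)-\la f,\varphi\ra\Big]dt+\int\big(\nu+\mu(x,u,v)\xi\big)\cdot\varphi\,d\sigma=(\rho v_0,\varphi(0)).
\end{equation}
\end{itemize}
\end{definition}

Both contact laws thus hold pointwise, almost everywhere with respect to the contact pressure. To state the result, we identify each sequence $(w^k)$ with the step function $w_h$ that equals $w^k$ on $I_k$.

\begin{theorem}\label{thm}
There is a structural constant $\mu_0>0$ with the following property. Let the assumptions of Definition \ref{def} hold, and suppose that
\[
\text{\rm(A)}\quad\bar\mu<\mu_0\qquad\qquad\text{or}\qquad\qquad\text{\rm(B)}\quad\text{the viscosity is decoupled.}
\]
Then \eqref{pde}--\eqref{coulomb} has a weak solution on $[0,\infty)$. More precisely, every sequence $h\to0$ has a subsequence along which the scheme \eqref{scheme}, \eqref{update} converges to a weak solution, in the sense that
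\[
u_h\to u\ \text{ in }L^\infty_\loc([0,\infty);V),\qquad v_h\to v\ \text{ in }L^2_\loc((0,\infty);V),\qquad\sigma_h\overset{*}{\rightharpoonup}\sigma .
\]
This solution satisfies $v\cdot\nu=0$ $\sigma$-a.e. With $\mathcal E(t):=\frac12(\rho v(t),v(t))+E(u(t))$, it obeys the energy balance
\begin{equation}\label{balance}
\mathcal E(t)+\int_0^tb(v,v)\,ds+\int_{(0,t)\times\Gamma}\mu(x,u,v)\,|Av|\,d\sigma=\mathcal E(0)+\int_0^t\la f,v\ra\,ds\qquad\text{for a.a.\ }t>0.
\end{equation}
\end{theorem}

\begin{remark}
The threshold $\mu_0$ does not depend on $W$, $g$, $f$ or the initial data. Case (B) covers the situations of Remarks \ref{rem:finite} and \ref{rem:two} for arbitrarily large friction coefficients. By \eqref{balance}, impacts dissipate no energy beyond viscosity and friction.
\end{remark}

\begin{remark}
We do not compute $\mu_0$, and we make no claim about uniqueness, about purely elastic bodies, or about large friction coefficients with a coupled viscosity. The static counterexample in \cite{BI} suggests that some threshold is to be expected for general anisotropic materials.
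\end{remark}

\section{Proof of the main result}\label{sec:proof}

For step functions we write $w_h^\pm:=w_h(\cdot\pm h)$ and $\partial_hw_h:=(w_h-w_h^-)/h$, and we set $P_h:=P(\nabla u_h)$. Our first task is to solve the discrete problem.

\begin{proposition}\label{prop}
For all sufficiently small $h$, the scheme defines unique $u^k\in\K$ and $\sigma^k\in\M$. Moreover, there are vector measures $\tau^k$ on $\Gamma$ such that
\begin{gather}
(\rho\,\partial_hv^k,\varphi)+b(v^k,\varphi)+(P(\nabla u^k),\nabla\varphi)+\la\sigma^k,\varphi\cdot\nu\ra+\la\tau^k,\varphi\ra=\la f^k,\varphi\ra\qquad\forall\varphi\in V,\label{EL}\\
\la\sigma^k,g-u^k\cdot\nu\ra=0,\qquad\la\sigma^k,v^k\cdot\nu\ra\ge0,\label{dsig}\\
\tau^k=A\tau^k,\qquad|\tau^k|\le q^{k-1}\le\bar\mu\sigma^{k-1},\qquad\la\tau^k,v^k\ra=\int_\Gamma|Av^k|\,dq^{k-1}.\label{dcoul}
\end{gather}
\end{proposition}

\textbf{Proof}

Assume that $\sigma^{k-1}\in\M$. The friction term in $F^k$ is convex and continuous on $V$. By (H3), the functional $E(u)+\frac L2\|\nabla u\|^2$ is convex. For small $h$, independently of $k$, the quadratic terms of $F^k$ dominate $L\|\nabla\cdot\|^2$. Hence $F^k$ is uniformly convex and has a unique minimizer $u^k$ in $\K$.

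The friction term is the norm of $L^1(q^{k-1})$ composed with a continuous affine map. The sum and chain rules for subdifferentials therefore give a measure $\tau^k$ satisfying \eqref{dcoul} and a functional $\ell\in V^*$ with
\[
\la\ell,\varphi-u^k\ra\le0\qquad\forall\varphi\in\K,
\]
such that \eqref{EL} holds with $\la\ell,\varphi\ra$ in place of $\la\sigma^k,\varphi\cdot\nu\ra$. Since $A\nu=0$, formula \eqref{update} says that $\la\sigma^k,\psi\ra=\la\ell,\psi\nu\ra$.

If $\psi\ge0$ on $\Gamma_C$, then $u^k-\psi\nu\in\K$, so $\sigma^k\in\M$. For each $\varphi\in V$, both fields $u^k\pm(\varphi-(\varphi\cdot\nu)\nu)$ lie in $\K$. Thus $\la\ell,\varphi\ra=\la\sigma^k,\varphi\cdot\nu\ra$, which proves \eqref{EL}. Testing with $u^k+(g-u^k\cdot\nu)\nu\in\K$ gives the first relation in \eqref{dsig}. It implies $h\la\sigma^k,v^k\cdot\nu\ra=\la\sigma^k,g-u^{k-1}\cdot\nu\ra\ge0$. \hfill$\Box$

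\begin{lemma}\label{lem:bounds}
For each $T>0$ there is a constant $C_T$, independent of small $h$, such that
\[
\sup_{t\le T}\big(\|v_h(t)\|+\|u_h(t)\|_{H^1}\big)+\|v_h\|_{L^2(0,T;V)}+\|\rho\,\partial_hv_h\|_{L^2(0,T;H^{-1})}\le C_T .
\]
\end{lemma}

\textbf{Proof}

We test \eqref{EL} with $hv^k$. Both contact terms are non-negative by \eqref{dsig} and \eqref{dcoul}. With $\mathcal E^k:=\frac12(\rho v^k,v^k)+E(u^k)$, assumption (H3) yields
\begin{equation}\label{denergy}
\mathcal E^k-\mathcal E^{k-1}+h\,b(v^k,v^k)\le h\la f^k,v^k\ra+\tfrac L2h^2\|\nabla v^k\|^2 .
\end{equation}
The inequalities of Korn and Young and the discrete Gronwall lemma give the first three bounds. The last one follows from \eqref{EL} with $\varphi\in H^1_0(\Omega;\R^m)$. \hfill$\Box$

We now introduce the impulses $S^k:=h\sum_{l=1}^k\sigma^l$ and $\Lambda^k:=h\sum_{l=1}^k\tau^l$. Summing \eqref{EL}, we obtain
\begin{equation}\label{summed}
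(\rho(v^k-v_0),\varphi)+b(u^k-u_0,\varphi)+\int_0^{t_k}\!(P_h,\nabla\varphi)\,ds+\la S^k,\varphi\cdot\nu\ra+\la\Lambda^k,\varphi\ra=\int_0^{t_k}\!\la f,\varphi\ra\,ds .
\end{equation}
We also regard $\sigma_h$ and $\tau_h$ as measures on $[0,\infty)\times\Gamma$.

\begin{corollary}\label{cor}
Along a subsequence, and locally uniformly in $t\ge0$,
\begin{gather*}
u_h(t)\rightharpoonup u(t)\ \text{in }V,\qquad v_h(t)\rightharpoonup v(t),\quad P_h(t)\rightharpoonup\bar P(t)\ \text{in }L^2(\Omega),\\
S_h(t)\rightharpoonup S(t)\ \text{in }H^1(\Omega)^*,\qquad\Lambda_h(t)\rightharpoonup\Lambda(t)\ \text{in }V^* .
\end{gather*}
The limits have the following properties.
\begin{itemize}
\item[(i)] $u\in H^1_\loc([0,\infty);V)$, $u(t)\in\K$ and $v=\partial_tu$ is weakly continuous in $L^2(\Omega)$. Moreover, $v_h\to v$ in $L^2_\loc([0,\infty);L^2(\Omega))$.
\item[(ii)] The limits satisfy \eqref{summed} at every time, with $\bar P$ in place of $P_h$. The function $S$ is norm continuous, $S(0)=0$ and $S(t)-S(s)\in\M$ for $s\le t$. Furthermore, $\Lambda=A\Lambda$ and $|\Lambda(t)|\le\bar\mu S(t)$.
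\item[(iii)] $\sigma_h$ and $\sigma_h^-$ converge weakly$^*$ to a measure $\sigma$ with $\sigma(\{t\}\times\Gamma)=0$ for all $t$. The measures $\tau_h$ converge weakly$^*$ to a measure $\tau=A\tau$ with $|\tau|\le\bar\mu\sigma$.
\end{itemize}
\end{corollary}

\textbf{Proof}

By Lemma \ref{lem:bounds}, the increments between times $s,t\le T$ of $u_h$ in $V$, of $P_h$ in $L^2$ and of $\rho v_h$ in $H^{-1}$ are bounded by $C(|t-s|+h)^{1/2}$. The Arzel\`a--Ascoli theorem gives the first three convergences, with weakly continuous limits. In particular, $\rho v_h\to\rho v$ in $H^{-1}$ locally uniformly in time. Lemma \ref{lem:interp} then shows that $v_h\to v$ in $L^2$, and (i) follows.

Equation \eqref{summed} with $\varphi=\psi\nu$ does not contain $\Lambda^k$. It shows that $S_h$ is bounded and converges as claimed. Its limit shows that $S$ is norm continuous, because $L^2$ embeds compactly into $V^*$. The convergence of $\Lambda_h$ follows from \eqref{summed} as well, and the rest of (ii) is inherited from Proposition \ref{prop}. Finally, $\sigma_h([0,t]\times\Gamma)$ tends to the continuous function $\la S(t),1\ra$. After extracting a further subsequence, this and \eqref{dcoul} give (iii). \hfill$\Box$

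From now on we keep this subsequence fixed. We put $\kappa=1$ in case (A) and $\kappa=0$ in case (B). The next lemma is the first of the two compactness results.

\begin{lemma}\label{lem:disp}
There is a structural constant $\mu_1>0$ such that, if $\kappa\bar\mu<\mu_1$, then $u_h\to u$ in $L^\infty_\loc([0,\infty);V)$. In particular, $\bar P=P(\nabla u)$.
\end{lemma}

\textbf{Proof}

Let $D(t):=\limsup_{h\to0}\|u_h(t)-u(t)\|_{H^1}$, which is a continuous function of $t$. Fix $t>0$ and let $N=N(h)$ be such that $t\in I_N$. For $k\le N$ we write $\delta u^k:=u^k-u(t_k)$, and we define $\delta v^k$, $\delta S^k$ and $\delta\Lambda^k$ in the same way. Let $\pi_h(s)\in V^*$ be the functional $\varphi\mapsto(P_h(s)-\bar P(s),\nabla\varphi)$. Subtracting from \eqref{summed} its limit at time $t_k$, we find
\begin{equation}\label{split}
\delta u^k=-(Z_1^k+Z_2^k+Z_3^k+Z_4^k),
\end{equation}
where
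\[
Z_1^k:=G(\nu\,\delta S^k),\qquad Z_2^k:=G\,\delta\Lambda^k,\qquad Z_3^k:=G(\rho\,\delta v^k-\delta u^k),\qquad Z_4^k:=\int_0^{t_k}G\pi_h(s)\,ds .
\]
The operator $G:V^*\to L^2(\Omega)$ is compact. By Corollary \ref{cor}, the numbers $\zeta_h:=\max_{k\le N,\,i\le3}\|Z_i^k\|$ therefore tend to zero.

\textit{Step 1: Majorants which do not depend on $k$.} Let $K_\varepsilon(x):=e^{-|x|/\varepsilon}/(4\pi|x|)$ for $0<\varepsilon\le1$. Convolution with $K_\varepsilon$ is the Fourier multiplier $(\varepsilon^{-2}+|\omega|^2)^{-1}$ on $\R^3$. Consequently, for measures $s$ on $\Gamma$ which belong to $H^1(\Omega)^*$,
\begin{equation}\label{yukawa}
\|K_\varepsilon*s\|_{H^1}\le\|s\|_*,\qquad\|K_\varepsilon*s\|\le\varepsilon\|s\|_*,\qquad\lim_{\varepsilon\to0}\|K_\varepsilon*s\|_{H^1}=0 .
\end{equation}
Choose $\varepsilon_h\to0$ so slowly that $\varepsilon_h^{-3/2}\zeta_h\to0$, and set
\[
p_h:=K_{\varepsilon_h}*\big(S^N+S(t_N)\big),\qquad e_h:=\int_0^{t_N}|G\pi_h(s)|\,ds .
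\]
Since the impulses increase with time, we have, for all $k\le N$,
\[
|\nu\,\delta S^k|\le S^N+S(t_N),\qquad|\delta\Lambda^k|\le\bar\mu\big(S^N+S(t_N)\big).
\]
We apply Lemma \ref{lem:pot} with $\varepsilon=\varepsilon_h$ and use that $|x|^{-1}\le4\pi eK_\varepsilon(x)$ for $|x|<\varepsilon$. This gives numbers $\eta_h\to0$ such that, near $\Gamma$ and for all $k\le N$,
\begin{equation}\label{major}
|Z_1^k|\le C_1p_h+\eta_h,\qquad|Z_2^k\cdot\nu|\le C_1\kappa\bar\mu\,p_h+\eta_h,\qquad|Z_3^k|\le\eta_h,\qquad|Z_4^k|\le e_h .
\end{equation}
To justify the factor $\kappa$, consider case (B). There $G$ commutes with $Q$, and $\delta\Lambda^k$ vanishes on $QV$. Hence $QZ_2^k=0$, and so $Z_2^k\cdot\nu=0$.

Next we estimate the majorants. We write $S^N+S(t_N)=\delta S^N+2S(t_N)$ and recall that $S(t_N)\to S(t)$ in norm. Then \eqref{yukawa} gives
\begin{equation}\label{ph}
p_h\rightharpoonup0\ \text{ in }H^1(\Omega),\qquad\|p_h\|_{H^1}\le\|\delta S^N\|_*+o(1).
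\end{equation}
For each $s$ we have $G\pi_h(s)\to0$ in $L^2$. By (H3) and weak lower semicontinuity, $\|\bar P(s)-P(\nabla u(s))\|\le LD(s)$, so that $\limsup\|P_h(s)-\bar P(s)\|\le2LD(s)$. Dominated convergence and Fatou's lemma now show that
\begin{equation}\label{eh}
e_h\rightharpoonup0\ \text{ in }H^1(\Omega),\qquad\limsup_{h\to0}\big(\|e_h\|_{H^1}+\|Z_4^N\|_{H^1}\big)\le C\int_0^tD\,ds .
\end{equation}

\textit{Step 2: The normal impulse.} Since $u(t_k)\in\K$, the first relation in \eqref{dsig} implies
\[
\la\sigma^k,\delta u^k\cdot\nu\ra=\la\sigma^k,g-u(t_k)\cdot\nu\ra\ge0 .
\]
We insert \eqref{split}, sum over $k$ and use \eqref{major}:
\begin{equation}\label{upper}
\sum_{k=1}^Nh\la\sigma^k,Z_1^k\cdot\nu\ra\le\la S^N,C_1\kappa\bar\mu\,p_h+e_h+2\eta_h\ra=\la\delta S^N,C_1\kappa\bar\mu\,p_h+e_h\ra+o(1).
\end{equation}
The last equality holds because $p_h$ and $e_h$ tend weakly to zero. On the left-hand side we decompose
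\[
h\sigma^k=(\delta S^k-\delta S^{k-1})+\big(S(t_k)-S(t_{k-1})\big).
\]
The first part contributes $\sum_ka(Z_1^k-Z_1^{k-1},Z_1^k)\ge\frac12a(Z_1^N,Z_1^N)$, since $Z_1^0=0$. This is at least $c_1\|\delta S^N\|_*^2$, because $\la\delta S^N,\psi\ra=a(Z_1^N,\psi\nu)$ for all $\psi\in H^1(\Omega)$. The second part belongs to $\M$. By \eqref{major}, its total contribution is at most $\la S(t_N),C_1p_h+\eta_h\ra$ in modulus, and this tends to zero.

Let $d:=\limsup\|\delta S^N\|_*$. Combining \eqref{ph}--\eqref{upper}, we arrive at
\[
c_1d^2\le C_1\kappa\bar\mu\,d^2+C\,d\int_0^tD\,ds .
\]
With $\mu_1:=c_1/C_1$, it follows that $d\le C\int_0^tD\,ds$.

\textit{Step 3: Conclusion.} We have $\limsup\|Z_1^N\|_{H^1}\le Cd$. Since $|Z_2^N|\rightharpoonup0$ in $H^1(\Omega)$,
\[
a(Z_2^N,Z_2^N)=\la\delta\Lambda^N,Z_2^N\ra\le\bar\mu\la S^N+S(t_N),|Z_2^N|\ra=\bar\mu\la\delta S^N,|Z_2^N|\ra+o(1),
\]
and therefore $\limsup\|Z_2^N\|_{H^1}\le C\bar\mu d$. Moreover, $Z_3^N\to0$ in $V$, as $L^2$ embeds compactly into $V^*$. From \eqref{split} and \eqref{eh} we conclude that $D(t)\le C\int_0^tD\,ds$, with $C$ independent of $t$. Hence $D=0$. The convergence is locally uniform by the equicontinuity noted in the proof of Corollary \ref{cor}. \hfill$\Box$

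We assume $\kappa\bar\mu<\mu_1$ in the sequel. Passing to the limit in \eqref{EL} with a test function $\varphi$ as in Definition \ref{def}, we obtain
\begin{equation}\label{weaktau}
\int_0^\infty\!\Big[-(\rho v,\partial_t\varphi)+b(v,\varphi)+(P(\nabla u),\nabla\varphi)-\la f,\varphi\ra\Big]dt+\int\varphi\cdot\nu\,d\sigma+\int\varphi\cdot d\tau=(\rho v_0,\varphi(0)).
\end{equation}
It remains to identify the contact forces. For compactly supported step functions we use the following discrete counterpart of the norm of $\X$:
\begin{equation}\label{dnorm}
[w]_h^2:=\sum_{k\in\mathbb Z}\sum_{j\ge1}\frac{\|w^{k+j}-w^k\|^2}{j^2},\qquad\|w\|_h^2:=\int_\R\|w\|_{H^1}^2\,dt+[w]_h^2 .
\end{equation}
Its properties are collected in Lemma \ref{lem:norm}. Let $\Pi_h$ denote averaging over the intervals $I_k$. We say that step functions $y_h$ \textit{converge strongly} to $y\in\X$ if their supports lie in a fixed compact subset of $(0,\infty)$ and $\|y_h-\Pi_hy\|_h\to0$. By Lemma \ref{lem:norm}(i), the shifted functions $y_h^-$ then converge strongly to $y$ as well.

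For $0\le\theta\in C_c^\infty((0,\infty))$, let $\theta_h$ be the step function with values $\theta(t_k)$. Multiplying \eqref{EL} by $\theta_h$ gives
\begin{equation}\label{loc}
\big(\rho\,\partial_h(\theta_hv_h),\varphi\big)+b(\theta_hv_h,\varphi)+\theta_h\la\sigma_h,\varphi\cdot\nu\ra+\theta_h\la\tau_h,\varphi\ra=\la\ell_h,\varphi\ra\qquad\forall\varphi\in V,
\end{equation}
where
\[
\la\ell_h,\varphi\ra:=\theta_h\la f_h,\varphi\ra-\theta_h(P_h,\nabla\varphi)+(\partial_h\theta_h)(\rho v_h^-,\varphi).
\]
By Corollary \ref{cor} and Lemma \ref{lem:disp}, $\ell_h$ converges in the norm of $L^2(\R;V^*)$. Its limit $\ell$ is given by the same formula with $\theta$, $\theta'$, $f$, $P(\nabla u)$ and $v$. From \eqref{weaktau} we see that
\begin{equation}\label{interior}
\rho\,\partial_t(\theta v)=\operatorname{div}\big(\B\nabla(\theta v)\big)+\ell\qquad\text{in }L^2(\R;H^{-1}).
\end{equation}

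\begin{lemma}\label{lem:energy}
We have $v\in\X_\loc$ and $\sup_h\|\theta_hv_h\|_h<\infty$. For each compact $J\subset(0,\infty)$ and all step functions $y$ supported in $J$,
\begin{equation}\label{dual}
\int|y|\,d\big(\sigma_h+\sigma_h^-+|\tau_h|\big)\le C_J\|y\|_h ,
\end{equation}
and $\sigma$ has finite energy. Furthermore, let $y_h$ converge strongly to $y$. Let $\Phi(t,x,z)$ be continuous, uniformly Lipschitz in $z$ and zero for $t$ outside a compact subset of $(0,\infty)$. Then
\begin{equation}\label{conv}
\int\Phi(t,x,y_h)\,d\lambda_h\to\int\Phi(t,x,y)\,d\lambda\qquad\text{for }(\lambda_h,\lambda)=(\sigma_h,\sigma),\ (\sigma_h^-,\sigma),\ (\tau_h,\tau).
\end{equation}
\end{lemma}

\textbf{Proof}

The first two assertions follow from Lemma \ref{lem:norm}(iii), \eqref{interior} and Lemma \ref{lem:bounds}. Choose $\theta=1$ near $J$ and test \eqref{loc} with $|y|\nu$. The friction term vanishes, and Lemma \ref{lem:norm}(i),(ii) give \eqref{dual} for $\sigma_h$. The bounds for $\sigma_h^-$ and $\tau_h$ follow by a shift and \eqref{dcoul}. For Lipschitz functions $y$ supported in $J$ we deduce
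\[
\int|y|\,d\sigma=\lim_{h\to0}\int\Pi_h|y|\,d\sigma_h\le C\|y\|_\X ,
\]
so $\sigma$ has finite energy.

To prove \eqref{conv}, approximate $y$ in $\X$ by a smooth function $\tilde y$, supported in a fixed slightly larger interval. Replacing $y_h$ by $\Pi_h\tilde y$ and $y$ by $\tilde y$ changes the two sides by at most $C\|y-\tilde y\|_\X+o(1)$. For $\tilde y$ the claim holds because $\Pi_h\tilde y\to\tilde y$ uniformly and $\lambda_h\overset*\rightharpoonup\lambda$. \hfill$\Box$

We can now verify the Signorini condition and show that the pressure does no work.

\begin{lemma}\label{lem:sig}
The functions $\theta_hu_h$ converge strongly to $\theta u$. Moreover, $u\cdot\nu=g$ and $v\cdot\nu=0$ hold $\sigma$-a.e.
\end{lemma}

\textbf{Proof}

The difference $\theta_hu_h-\Pi_h(\theta u)$ tends to zero in $L^2(\R;H^1)$ by Lemma \ref{lem:disp}. Its discrete time derivative is bounded in $L^2(\R;L^2)$. So the first assertion follows from Lemma \ref{lem:norm}(iii). With $\gamma:=g-u\cdot\nu$, the same argument shows that $\theta_h(g-u_h\cdot\nu)$ converges strongly to $\theta\gamma$. By \eqref{dsig} and \eqref{conv},
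\begin{equation}\label{gap}
\int\theta\gamma\,d\sigma=0 .
\end{equation}
Let $\delta\in\R$ be small and let $\phi\ge0$ be a Lipschitz function of $(t,x)$. The function $y=\phi\,\theta\,\gamma(\cdot+\delta)$ lies in $\X$ and is non-negative a.e.\ on $\R\times\Gamma_C$. As $\sigma^k\in\M$, we have $\int y\,d\sigma=\lim\int\Pi_hy\,d\sigma_h\ge0$. Thus $\theta\gamma(\cdot+\delta)\ge0$ $\sigma$-a.e.

Taking $\delta=0$ and using \eqref{gap}, we find $\gamma=0$ $\sigma$-a.e. Hence, $\sigma$-a.e., the quotient $\theta(\gamma(\cdot+\delta)-\gamma)/\delta$ is non-negative for $\delta>0$ and non-positive for $\delta<0$. Since $v\in\X_\loc$, this quotient converges to $-\theta v\cdot\nu$ in $\X$, and therefore in $L^1(\sigma)$, as $\delta\to0$. It follows that $v\cdot\nu=0$ $\sigma$-a.e. \hfill$\Box$

This information supplies the sign needed for the second compactness result.

\begin{lemma}\label{lem:vel}
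There is a structural constant $\mu_2>0$ such that, if in addition $\kappa\bar\mu<\mu_2$, then $\theta_hv_h$ converges strongly to $\theta v$.
\end{lemma}

\textbf{Proof}

Set $w_h:=\theta_hv_h-\Pi_h(\theta v)$ and $\alpha:=\limsup\|w_h\|_{L^2(\R;H^1)}$. We call a sequence $\varphi_h$ of $V$-valued step functions a \textit{null sequence} if $\|\varphi_h\|_h$ is bounded and $\varphi_h\to0$ in $L^2(\R;L^2)$. The functions $w_h$ form a null sequence.

For $\varphi\in H^1_0(\Omega;\R^m)$ the contact terms in \eqref{loc} vanish. Also, $\rho\,\partial_h\Pi_h(\theta v)\to\rho\,\partial_t(\theta v)$ in $L^2(\R;H^{-1})$. Comparison with \eqref{interior} shows that $\rho\,\partial_hw_h-\operatorname{div}(\B\nabla w_h)\to0$ in this space. Lemma \ref{lem:norm}(iii) then yields
\begin{equation}\label{alpha}
\limsup_{h\to0}\|w_h\|_h\le C_2\,\alpha .
\end{equation}

For every null sequence $\varphi_h$ we claim that
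\begin{equation}\label{null}
\int_\R\Big[(\rho\,\partial_hw_h,\varphi_h)+b(w_h,\varphi_h)+\theta_h\la\sigma_h,\varphi_h\cdot\nu\ra+\theta_h\la\tau_h,\varphi_h\ra\Big]dt\to0 .
\end{equation}
Indeed, $\varphi_h\rightharpoonup0$ in $L^2(\R;V)$, so the integrals of $\la\ell_h,\varphi_h\ra$ and $b(\Pi_h(\theta v),\varphi_h)$ tend to zero. The integral of $(\rho\,\partial_h\Pi_hy,\varphi_h)$ tends to zero for smooth $y$ with compact support. By density and Lemma \ref{lem:norm}(i),(ii), it does so for $y=\theta v$ too. Now \eqref{null} follows from \eqref{loc}.

By \eqref{dsig}, \eqref{conv} and Lemma \ref{lem:sig},
\begin{equation}\label{sign}
\liminf_{h\to0}\int_\R\theta_h\la\sigma_h,w_h\cdot\nu\ra\,dt\ge-\int\theta^2\,v\cdot\nu\,d\sigma=0 .
\end{equation}
We choose $\varphi_h=w_h$ in \eqref{null}. The first term is non-negative by Lemma \ref{lem:norm}(ii). Korn's inequality, \eqref{sign} and \eqref{dcoul} give
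\begin{equation}\label{first}
c_2\,\alpha^2\le\bar\mu\limsup_{h\to0}\int_\R\theta_h\la\sigma_h^-,|w_h|\ra\,dt=\bar\mu\limsup_{h\to0}\int_\R\theta_h\la\sigma_h,|w_h^+|\ra\,dt .
\end{equation}
In the last step we shifted the time and used \eqref{dual} together with $|\theta_h^+-\theta_h|\le Ch$.

Next we choose the null sequence $\varphi_h=|w_h^+|\nu$, for which the friction term in \eqref{null} vanishes. This gives
\begin{equation}\label{second}
\int_\R\theta_h\la\sigma_h,|w_h^+|\ra\,dt=-\int_\R\Big[\big(\rho\,\partial_hw_h,|w_h^+|\nu\big)+b\big(w_h,|w_h^+|\nu\big)\Big]dt+o(1).
\end{equation}

In case (A), Lemma \ref{lem:norm}(i),(ii) and \eqref{alpha} bound the upper limit of \eqref{second} by $C_3\alpha^2$. So \eqref{first} forces $\alpha=0$ if $\bar\mu<\mu_2:=c_2/C_3$.

In case (B), we first choose $\varphi_h=Qw_h$ in \eqref{null}. By \eqref{decoupled}, the friction term vanishes, the pressure term is the one in \eqref{sign}, and $w_h$ may be replaced by $Qw_h$ in the other two terms. Hence $Qw_h\to0$ in $L^2(\R;H^1)$, and Lemma \ref{lem:norm}(iii) gives $\|Qw_h\|_h\to0$. Since $\nu=Q\nu$, we may also replace $w_h$ by $Qw_h$ in the first argument of both terms on the right of \eqref{second}. Thus \eqref{second} tends to zero, and $\alpha=0$ for any $\bar\mu$.

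In both cases the assertion follows from \eqref{alpha}. \hfill$\Box$

We set $\mu_0:=\min\{\mu_1,\mu_2\}$, so that all the preceding lemmas apply under the assumptions of Theorem \ref{thm}, and we turn to Coulomb's law. By Lemmas \ref{lem:sig} and \ref{lem:vel}, the triple $(u_h^-,v_h^-,v_h)$ converges strongly to $(u,v,v)$ after multiplication by any cut-off function in time.

For continuous $\varphi$ with compact support in $(0,\infty)\times\Gamma$, relation \eqref{dcoul} gives
\[
\Big|\int\varphi\cdot d\tau_h\Big|\le\int\mu(x,u_h^-,v_h^-)\,|\varphi|\,d\sigma_h^- .
\]
By \eqref{conv}, we conclude that $|\tau|\le\mu(x,u,v)\sigma$. Again by \eqref{dcoul},
\[
\int\theta\,v_h\cdot d\tau_h=\int\theta\,\mu(x,u_h^-,v_h^-)\,|Av_h|\,d\sigma_h^- .
\]
On the left we can apply \eqref{conv} directly. On the right we can do so after replacing $|Av_h|$ by $\min\{|Av_h|,M\}$. The error is at most $\bar\mu\int\theta(|v_h|-M)_+\,d\sigma_h^-$. By \eqref{conv} once more, its limit tends to zero as $M\to\infty$. Therefore
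\begin{equation}\label{friction}
\int\theta\,v\cdot d\tau=\int\theta\,\mu(x,u,v)\,|Av|\,d\sigma .
\end{equation}
Where $\mu(x,u,v)>0$, we define $\xi$ by $\tau=\mu(x,u,v)\,\xi\,\sigma$. Then $\xi=A\xi$ and $|\xi|\le1$, so \eqref{friction} implies $\xi\cdot Av=|Av|$ $\sigma$-a.e.\ on this set. On its complement we put $\xi=Av/|Av|$ if $Av\ne0$, and $\xi=0$ otherwise. Now \eqref{weaktau} becomes \eqref{weak}, and $(u,\sigma,\xi)$ is a weak solution.

Finally, we derive the energy balance by testing \eqref{loc} with $y_h=\theta_hv_h$. The integral of $(\rho\,\partial_hy_h,y_h)$ tends to zero. This is clear if $y_h$ is replaced by $\Pi_h\tilde y$ with smooth $\tilde y$, and it carries over to $y_h$ by Lemmas \ref{lem:vel} and \ref{lem:norm}(i),(ii). With \eqref{conv}, Lemma \ref{lem:sig} and \eqref{friction} we obtain
\[
\int_0^\infty\theta^2\Big[b(v,v)+\frac d{dt}E(u)-\la f,v\ra\Big]dt+\int\theta^2\mu(x,u,v)\,|Av|\,d\sigma=\int_0^\infty\theta\theta'\,(\rho v,v)\,dt .
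\]
Letting $\theta$ approach the indicator function of $(s,t)$ gives the energy balance between almost all times $0<s<t$. Summing \eqref{denergy} and passing to the limit shows that $\limsup_{s\to0}\mathcal E(s)\le\mathcal E(0)$. The opposite inequality for the lower limit follows from the continuity of $u$ and the weak continuity of $v$. We may therefore let $s\to0$, which yields \eqref{balance} and completes the proof of Theorem \ref{thm}.

\appendix
\section{Appendix}

We begin with an interpolation inequality, which for constant $\rho$ is classical \cite{LM}. Note that $w$ is not required to vanish on the boundary.

\begin{lemma}\label{lem:interp}
For all real- or complex-valued $w\in H^1(\Omega)$ we have $\|w\|^2\le C_4\|w\|_{H^1}\|\rho w\|_{H^{-1}}$.
\end{lemma}

\textbf{Proof}

For small $r>0$ let $\chi:=\min\{1,\operatorname{dist}(\cdot,\partial\Omega)/r\}$. Since $\chi^2\bar w\in H^1_0(\Omega)$,
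\[
\int_\Omega\rho\chi^2|w|^2\,dx\le\|\rho w\|_{H^{-1}}\big(\|w\|_{H^1}+2r^{-1}\|\chi w\|\big).
\]
Along each inner normal we have $\int_0^r|w|^2\le2\int_r^{2r}|w|^2+2r^2\int_0^{2r}|w'|^2$. Integration over $\partial\Omega$ gives $\|w\|^2\le C(\|\chi w\|^2+r^2\|\nabla w\|^2)$. With Young's inequality it follows that
\[
\|w\|^2\le C\big(r^2\|w\|_{H^1}^2+r^{-2}\|\rho w\|_{H^{-1}}^2\big).
\]
For $r$ bounded away from zero this inequality is trivial, so it holds for all $r>0$. It remains to optimize in $r$. \hfill$\Box$

The next lemma lists the properties of the norm \eqref{dnorm}. Its constants are structural and, in particular, independent of $h$.

\begin{lemma}\label{lem:norm}
Let $w,\varphi$ be compactly supported step functions with values in $H^1(\Omega)$, and let $y\in\X$ have compact support.
\begin{itemize}
\item[(i)] $\|w^\pm\|_h=\|w\|_h$, $\ \||w|\|_h\le\|w\|_h$, $\ \||w|\nu\|_h\le C\|w\|_h$ and $\|\Pi_hy\|_h\le C\|y\|_\X$.
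\item[(ii)] $\int_\R(\rho\,\partial_hw,w)\,dt\ge0$ and $\big|\int_\R(\rho\,\partial_hw,\varphi)\,dt\big|\le C[w]_h[\varphi]_h$.
\item[(iii)] $[w]_h^2\le C\|w\|_{L^2(\R;H^1)}\|\rho\,\partial_hw\|_{L^2(\R;H^{-1})}$. Moreover, every $z\in L^2(\R;H^1)$ with $\rho\,\partial_tz\in L^2(\R;H^{-1})$ belongs to $\X$.
\end{itemize}
\end{lemma}

\textbf{Proof}

The first three statements in (i) are immediate from the definition. The fourth follows from Jensen's inequality, since $|t-s|\le2jh$ for $s\in I_k$ and $t\in I_{k+j}$. The first integral in (ii) equals $\frac12\sum_k\|\sqrt\rho\,(w^k-w^{k-1})\|^2$.

For the remaining statements, let $\hat w(\vartheta):=\sum_kw^ke^{-ik\vartheta}$. For $|\vartheta|\le\pi$, the sum
\[
\sum_{j\ge1}j^{-2}|e^{ij\vartheta}-1|^2=\pi|\vartheta|-\tfrac12\vartheta^2
\]
is comparable to $|1-e^{-i\vartheta}|$. By Parseval's identity, $[w]_h^2$ is thus comparable to $\int_{-\pi}^\pi|1-e^{-i\vartheta}|\,\|\hat w(\vartheta)\|^2d\vartheta$. The sequence $w^k-w^{k-1}$ has the transform $(1-e^{-i\vartheta})\hat w$, so the bound in (ii) follows from the Cauchy--Schwarz inequality. For (iii), we apply Lemma \ref{lem:interp} to $\hat w(\vartheta)$ before using that inequality. The claim about $z$ is proved in the same way with the Fourier transform on $\R$. \hfill$\Box$

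The last lemma is the pointwise estimate behind the majorants \eqref{major}. Its proof uses the duality argument which is customary for Green functions, cf.\ \cite{HK}. Fix $r_0\in(0,1]$ such that $\operatorname{dist}(\Gamma,\Gamma_D)>4r_0$, and write $\Omega_r(x):=\Omega\cap B_r(x)$.

\begin{lemma}\label{lem:pot}
Let $F\in L^2(\Omega;\R^m)$, and let $\lambda$ be a vector measure on $\Gamma$ with $|\lambda|\le s$ for some $s\in\M$. Then $w=G(\lambda+F)$ satisfies
\[
|w(x)|\le C_5\Big(\int_{B_\varepsilon(x)}\frac{d|\lambda|(z)}{|x-z|}+\varepsilon^{-3/2}\|w\|+\varepsilon^{1/2}\|F\|\Big)
\]
for all $0<\varepsilon\le r_0$ and all $x\in\Omega$ with $\operatorname{dist}(x,\Gamma)<r_0$.
\end{lemma}

\textbf{Proof}

We use the local $H^2$ estimate for coercive systems with Lipschitz coefficients, in the interior and at a $C^{1,1}$ boundary with the natural boundary condition \cite[Theorems 4.16 and 4.18]{McLean}. Combined with Caccioppoli's inequality and the embedding $H^2\subset C^0$, it gives the following statement. Let $x\in\overline\Omega$ with $\operatorname{dist}(x,\Gamma)<2r_0$, and let $r\le r_0$. If $z\in V$ satisfies $a(z,\varphi)=(F,\varphi)$ for all $\varphi\in V$ supported in $B_r(x)$, then $z$ is continuous near $x$ and
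\begin{equation}\label{reg}
|z(x)|\le C\big(r^{-3/2}\|z\|_{L^2(\Omega_r(x))}+r^{1/2}\|F\|\big).
\end{equation}
The constant is independent of $r$. Indeed, rescaling $B_r(x)$ to the unit ball does not worsen the coercivity constant or the bounds for the coefficients and the boundary.

Let $x\in\Omega$ with $\operatorname{dist}(x,\Gamma)<2r_0$. Suppose first that $\lambda$ is supported outside $B_{2r}(x)$, where $r\le r_0$. Let $\Psi\in L^2$ be supported in $\Omega_r(x)$, and let $x'\in\operatorname{supp}\lambda$. Then \eqref{reg} at $x'$ and the inequalities of H\"older and Sobolev give
\[
|G\Psi(x')|\le Cr^{-1/2}\|G\Psi\|_{L^6}\le Cr^{-1/2}\|\Psi\|_{L^{6/5}}\le Cr^{1/2}\|\Psi\| .
\]
Since $(G\lambda,\Psi)=\la\lambda,G\Psi\ra$, it follows that $\|G\lambda\|_{L^2(\Omega_r(x))}\le Cr^{1/2}|\lambda|(\Gamma)$. Now \eqref{reg} at $x$ shows that $|G\lambda(x)|\le Cr^{-1}|\lambda|(\Gamma)$.

A general $\lambda$ is the sum of its restrictions to finitely many dyadic shells around $x$, each of which is again dominated by $s$. Applying the last bound to each of them, we get
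\begin{equation}\label{riesz}
|G\lambda(x)|\le C\int_\Gam\frac{d|\lambda|(z)}{|x-z|} .
\end{equation}

Finally, let $x$ and $\varepsilon$ be as in the statement, and let $\lambda'$ be the restriction of $\lambda$ to $B_\varepsilon(x)$. By \eqref{riesz} and Minkowski's inequality,
\[
\varepsilon^{-3/2}\|G\lambda'\|_{L^2(\Omega_\varepsilon(x))}\le C\varepsilon^{-1}|\lambda|(B_\varepsilon(x))\le C\int_{B_\varepsilon(x)}\frac{d|\lambda|(z)}{|x-z|} .
\]
The assertion follows from \eqref{riesz} for $G\lambda'$ and \eqref{reg} for $w-G\lambda'$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AS} J. Ahn and D.E. Stewart, \textit{Dynamic frictionless contact in linear viscoelasticity}, IMA J. Numer. Anal. 29: 43--71 (2009)

\bibitem{Andersson} L.-E. Andersson, \textit{Existence results for quasistatic contact problems with Coulomb friction}, Appl. Math. Optim. 42: 169--202 (2000)

\bibitem{BI} P. Ballard and F. Iurlano, \textit{Optimal existence results for the 2d elastic contact problem with Coulomb friction}, preprint (2023)

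\bibitem{BNSS} B. Bene\v{s}ov\'a, \v{S}. Ne\v{c}asov\'a, J. Scherz and A. Schl\"omerkemper, \textit{A variational approach to the modeling of compressible magnetoelastic materials}, arXiv:2410.15196 (2024)

\bibitem{CGK} A. \v{C}e\v{s}\'ik, G. Gravina and M. Kampschulte, \textit{Inertial evolution of non-linear viscoelastic solids in the face of (self-)collision}, Calc. Var. 63: 55 (2024)

\bibitem{Cocou} M. Cocou, \textit{Existence of solutions of a dynamic Signorini's problem with nonlocal friction in viscoelasticity}, Z. Angew. Math. Phys. 53: 1099--1109 (2002)

\bibitem{DG} E. De Giorgi, \textit{New problems on minimizing movements}, Boundary Value Problems for PDE and Applications: 81--98, Masson, Paris (1993)

\bibitem{DL} G. Duvaut and J.-L. Lions, \textit{Inequalities in Mechanics and Physics}, Springer-Verlag, Berlin (1976)

\bibitem{EJK} C. Eck, J. Jaru\v{s}ek and M. Krbec, \textit{Unilateral Contact Problems: Variational Methods and Existence Theorems}, Chapman \& Hall/CRC, Boca Raton (2005)

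\bibitem{FD} G. Friesecke and G. Dolzmann, \textit{Implicit time discretization and global existence for a quasi-linear evolution equation with nonconvex energy}, SIAM J. Math. Anal. 28: 363--380 (1997)

\bibitem{HK} S. Hofmann and S. Kim, \textit{The Green function estimates for strongly elliptic systems of second order}, Manuscripta Math. 124: 139--172 (2007)

\bibitem{Jarusek} J. Jaru\v{s}ek, \textit{Dynamic contact problems with given friction for viscoelastic bodies}, Czechoslovak Math. J. 46: 475--487 (1996)

\bibitem{JE} J. Jaru\v{s}ek and C. Eck, \textit{Dynamic contact problems with small Coulomb friction for viscoelastic bodies. Existence of solutions}, Math. Models Methods Appl. Sci. 9: 11--34 (1999)

\bibitem{JS} J. Jaru\v{s}ek and J. Star\'a, \textit{Solvability of a rational contact model with limited interpenetration in viscoelastodynamics}, Math. Mech. Solids 23: 1040--1048 (2018)

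\bibitem{KS} K.L. Kuttler and M. Shillor, \textit{Dynamic contact with Signorini's condition and slip rate dependent friction}, Electron. J. Differential Equations 2004 no. 83 (2004)

\bibitem{LM} J.-L. Lions and E. Magenes, \textit{Non-Homogeneous Boundary Value Problems and Applications I}, Springer-Verlag, Berlin (1972)

\bibitem{MO} J.A.C. Martins and J.T. Oden, \textit{Existence and uniqueness results for dynamic contact problems with nonlinear normal and friction interface laws}, Nonlinear Anal. 11: 407--428 (1987)

\bibitem{McLean} W. McLean, \textit{Strongly Elliptic Systems and Boundary Integral Equations}, Cambridge University Press, Cambridge (2000)

\bibitem{Moreau} J.J. Moreau, \textit{Unilateral contact and dry friction in finite freedom dynamics}, Nonsmooth Mechanics and Applications, CISM Courses and Lectures 302: 1--82, Springer-Verlag, Vienna (1988)

\bibitem{NJH} J. Ne\v{c}as, J. Jaru\v{s}ek and J. Haslinger, \textit{On the solution of the variational inequality to the Signorini problem with small friction}, Boll. Un. Mat. Ital. B (5) 17: 796--811 (1980)

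\bibitem{PS} A. Petrov and M. Schatzman, \textit{Mathematical results on existence for viscoelastodynamic problems with unilateral constraints}, SIAM J. Math. Anal. 40: 1882--1904 (2009)

\end{thebibliography}

\end{document}
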